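\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ve}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\nit}{\medskip\noindent}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Ran}{Ran}
\title{\bf Nonautonomous Hamiltonians:\\ ionization without a golden rule hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent
We study a Schr\"odinger operator with bound states, driven by a small localized potential $\ve f(t)\beta(x)$, where $f$ is a trigonometric polynomial. The decay theorems of Soffer--Weinstein and Kirr--Weinstein for this problem assume that the Fermi golden rule rate is positive. We prove that no such assumption is needed when $f$ is not periodic. For every nonzero profile $\beta$ and all small $\ve\ne0$, every solution scatters, and localized data decay locally at the dispersive rate. There is no restriction on the size of the frequencies, no Diophantine condition and no nonresonance condition on the eigenvalues. For periodic $f$ and one bound state, it suffices that one multiphoton rate, of any order, be positive. For two tones this is automatic, except possibly at frequency ratios in a locally finite set of rationals. The main step shows that a multiphoton cascade with two frequencies must radiate at some order. It uses a Carleman estimate for the heat equation at a complex zero of the forcing.
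\end{abstract}

\section{Introduction}

Let $H_0$ be a self-adjoint operator with both bound states and continuous spectrum, and let $W(t)$ be a localized, symmetric, time-dependent perturbation. The equation
\begin{equation}
i\partial_t\phi=(H_0+\ve W(t))\phi \label{eq:main}
\end{equation}
is the basic model of ionization by a weak field. Our main example is
\begin{equation}
i\partial_t\phi=\big(-\Delta+V(x)+\ve f(t)\beta(x)\big)\phi,\qquad
f(t)=\sum_{\nu\in S}f_\nu e^{-i\nu t},\label{eq:model}
\end{equation}
where $x\in\R^d$, the set $S$ is finite, and $V,\beta,f$ are real.

Soffer and Weinstein \cite{SW} treated $f=\cos\mu t$ and a single bound state, $H_0\psi_0=\lambda_0\psi_0$. For small $\ve$ they proved that solutions decay locally at the dispersive rate of $H_0$, provided that the golden rule rate is positive:
\begin{equation}
\Gamma=\frac\pi4\big(\beta\psi_0,\delta(H_0-\lambda_0-\mu)\beta\psi_0\big)>0.\label{eq:fgr}
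\end{equation}
Kirr and Weinstein \cite{KW1} extended this to almost periodic forcing, assuming that the sum of the rates over the forcing frequencies is positive.

These hypotheses fail for every $\beta$ if all the frequencies are smaller than $|\lambda_0|$. They can also fail at high frequencies. If $V$ is smooth, $\psi_0>0$ and $\varphi\in C_0^\infty$ is real, all the rates vanish for $\beta=\psi_0^{-1}\prod_{\nu\in S}(H_0-\lambda_0-\nu)\varphi$. This leads to the question: {\it can a bound state survive weak forcing when the golden rule rate is zero?}

For quasi-periodic forcing the answer is no. For instance, let $d=3$, let $V$ and $\beta$ be $O(\lan x\ran^{-10})$, and let zero be neither an eigenvalue nor a resonance of $H_0$. Let $\beta\not\equiv0$ be continuous and let $f$ be any trigonometric polynomial that is not periodic. Theorem \ref{th:qp} shows that for all small $\ve\neq0$
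\[
\|\lan x\ran^{-5}\phi(t)\|\le C|\ve|^{-A}\lan t\ran^{-3/2}\|\lan x\ran^{5}\phi(0)\|,
\]
with $C$ and $A$ independent of $\ve$. In particular, adding an arbitrarily weak incommensurate second tone to $\cos\mu t$ makes (\ref{eq:fgr}) unnecessary. Theorem \ref{th:two} gives the same conclusion for most periodic forcings with two tones. For the single tone of \cite{SW}, Theorem \ref{th:abs} replaces (\ref{eq:fgr}) by the positivity of any one of infinitely many rates. We do not decide whether a hypothesis can be dispensed with altogether in that case.

\nit{\it Multiphoton cascades}

Start from a bound state and keep, at each energy, only the term of lowest order in $\ve$. This gives a triangular system
\begin{equation}
(H_0-E)u_E=-\beta\sum_{\nu\in S_+}f_\nu u_{E-\nu},\label{eq:introcascade}
\end{equation}
where $S_+\subset S$ consists of the frequencies used by the shortest routes to $E$. Suppose that some $u_E$, of order $\ve^M$, contains an outgoing wave. Then the flux at energy $E$ is about $\ve^{2M}$ times the population of the bound state. By unitarity the total flux is bounded, so the time integral of the population is $O(\ve^{-2M})$. Sections 4 and 5 make this rigorous. Only finitely many energies enter, so small divisors play no role.

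\nit{\it Why two frequencies must radiate}

If no $u_E$ radiates, we sum (\ref{eq:introcascade}) with a complex amplitude $\kappa$ and a complex time. The sum $u$ is entire in $(\kappa,\tau)$ and solves the heat equation
\[
\partial_\tau u=-(H_0+\kappa\zeta(\tau)\beta)u,\qquad \zeta(\tau)=\sum_{\nu\in S_+}f_\nu e^{-\nu\tau}.
\]
The absence of radiation makes $u$ small at large $|x|$. Unique continuation then shows that $u$ has order less than $1$ in $\kappa$. If $S_+$ has two elements, $\zeta$ has a complex zero. Near that zero the potential is weaker, and the order drops below $1/2$. Energy estimates for imaginary $\kappa$ carry this improvement to nearby times. But a barrier of height $\kappa$ damps $u$ by a factor $e^{-c\sqrt\kappa}$, and a nonzero entire function of order less than $1/2$ cannot tend to zero along a ray. Section 7 gives the details.

\medskip
We close with a discussion of earlier work. Several bound states were treated in \cite{KW2}, under conditions on the second order rates. For periodic forcing, Floquet theory is available. It was used for multiphoton widths in \cite{Ya} and for local decay on the continuous subspace in \cite{GJY}. Complete ionization at arbitrary amplitude was proved for particular periodic models: a point interaction \cite{CCLR}, characteristic functions \cite{CCL}, and a class of radial forcings of hydrogen \cite{CLT}. The paper \cite{CCLR} also gives periodic forcings that do not ionize. The idea that a nonradiating solution solves an overdetermined system, which can be attacked with generating functions and the growth of entire functions, appears in \cite{CCL}. For quasi-periodic potentials, \cite{RS} proves dispersion when the whole potential is small, so that there are no bound states. Local decay on the scattering subspace in high dimensions is proved in \cite{SWu}, without deciding whether that subspace is the whole space. We know of no published ionization theorem for (\ref{eq:model}) that holds for every profile.

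Several of our tools are classical. We use Kato smoothness \cite{Ka}, Agmon's division theorem \cite{Ag}, a Carleman estimate of H\"ormander \cite{Ho}, and a parabolic Carleman estimate of the type in \cite{FI,FZ}. The passage from integrated to pointwise decay is a causal form of the localization of inverses in \cite{Ja}.

\nit{\bf Notations and terminology:} $C$ and $c$ are positive constants that may change from line to line. We write $\lan x\ran=(1+|x|^2)^{1/2}$ and $L^{2,a}=\lan x\ran^{-a}L^2(\R^d)$. The Hilbert space norm and the operator norm are both written $\|\cdot\|$. The inner product $(\cdot,\cdot)$ is linear in its second argument.

\section{General formulation and main results}

We consider (\ref{eq:main}) on a complex Hilbert space $\cH$, and write $U(t,s)$ for its unitary propagator.

\nit\underline{\bf Hypotheses on $H_0$:}

\nit{\bf (H1)} $H_0$ is self-adjoint. The weight $w$ is a bounded, injective, self-adjoint operator.

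\nit{\bf (H2)} The eigenvectors of $H_0$ span a nonzero finite-dimensional subspace of $\Ran w$.

\medskip
Let $P$ be the orthogonal projection onto this subspace, $P_c=1-P$, and $\Sigma$ the set of eigenvalues. For real $E$ let $P_E$ be the orthogonal projection onto $\ker(H_0-E)$. By (H2), $P=w\Pi w$ with $\Pi$ bounded.

\nit{\bf (H3)} \underline{Local decay:} $\|we^{-iH_0t}P_cw\|\le D(|t|)$, where $D:[0,\infty)\to(0,\infty)$ is nonincreasing and integrable, and $D(t)\le CD(2t)$.

\nit\underline{\bf Hypotheses on $W(t)$:}

\nit{\bf (H4)} $W(t)=f(t)\beta$, where $\beta=wbw$ with $b$ bounded and self-adjoint. The function $f=\sum_{\nu\in S}f_\nu e^{-i\nu t}$ is real, $S=-S$ is a finite subset of $\R$, and all $f_\nu\ne0$.

\medskip
The last hypothesis needs some definitions. By (H3), the operator
\[
G^c(z)=w(H_0-z)^{-1}P_cw=i\int_0^\infty e^{izt}\,we^{-iH_0t}P_cw\,dt
\]
is bounded and norm continuous on $\Im z\ge0$. Also $\Im G^c(z)\geq0$, and for real $E$ we have $\Im G^c(E)=\pi w\delta(H_0-E)P_cw$. The reduced resolvent
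\[
G_E(z)=w(H_0-E-z)^{-1}(1-P_E)w
\]
therefore has a norm limit $G_E$ as $z\to0$ with $\Im z>0$.

Let $\cE$ be the set of numbers obtained from an eigenvalue by adding finitely many elements of $S$. The passage from $E-\nu$ to $E$, with $\nu\in S$, is a {\it step}. A {\it grading} is a function $\ell:\cE\to\R$ such that
\[
\ell(E)\le\ell(E-\nu)+1\qquad(E\in\cE,\ \nu\in S).
\]
A step is {\it tight} if equality holds. Let $S(E)$ be the set of $\nu$ for which the step from $E-\nu$ to $E$ is tight. The {\it cascade} generated by $\psi\in\Ran P$ is defined by
\begin{equation}
q_E=-\sum_{\nu\in S(E)}f_\nu\,b\,y_{E-\nu},\qquad y_E=wP_E\psi+G_Eq_E,\label{eq:cascade}
\end{equation}
with $y_E=0$ when $\ell(E)<\min_\Sigma\ell$. This is a recursion on $\ell(E)$, and $q_E=q_E(\psi)$ is linear in $\psi$. Put
\begin{equation}
\Gamma_E(\psi)=\big(q_E,\Im G^c(E)q_E\big)+\|P_Ewq_E\|^2.\label{eq:rate}
\end{equation}
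The first term measures radiation at energy $E$. The second measures resonant transfer to a bound state of energy $E$.

\nit{\bf (H5)} \underline{Multiphoton resonance condition:} There is a grading for which $\psi=0$ is the only vector with $\Gamma_E(\psi)=0$ for all $E\in\cE$.

\medskip
Since $\Ran P$ has finite dimension, (H5) gives a finite set $\cF\subset\cE$ with
\begin{equation}
\sum_{E\in\cF}\Gamma_E(\psi)\ge c\|\psi\|^2.\label{eq:coercive}
\end{equation}
We fix such a set and put $M=\max_{\cF}\ell-\min_\Sigma\ell$. Then $M\ge1$.

\begin{theo}\label{th:abs}
Assume (H1)--(H5). There are $\ve_0>0$ and $C$ such that the following hold for $0<\ve\le\ve_0$.

(a) Every solution of (\ref{eq:main}) satisfies
\[
\int_\R\|w\phi(t)\|^2dt\le C\ve^{-2M}\|\phi(0)\|^2.
\]

(b) For every solution there are $\phi_\pm\in\Ran P_c$ with $\|\phi(t)-e^{-iH_0t}\phi_\pm\|\to0$ as $t\to\pm\infty$.

(c) For all real $t,s$,
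\[
\|wU(t,s)w\|\le C_\ve\,D(|t-s|).
\]
If $D(t)=C\lan t\ran^{-p}$ with $p>1$, then $C_\ve$ is bounded by a power of $1/\ve$.
\end{theo}

\nit{\bf Remark:} Suppose that $P$ has rank one. We may take $\ell(E)$ to be the least number of steps from $\lambda_0$ to $E$. For $f=\cos\mu t$ and $n\geq1$ this gives
\[
\Gamma_{\lambda_0+n\mu}(\psi_0)=\frac{\pi}{4^n}\big(g_n,\delta(H_0-\lambda_0-n\mu)P_cg_n\big),
\]
where $g_1=\beta\psi_0$ and $g_{n+1}=\beta(H_0-\lambda_0-n\mu-i0)^{-1}g_n$. If any one of these rates is positive, (H5) holds with $M=n$. The case $n=1$ is (\ref{eq:fgr}), and (c) is then the local decay estimate of \cite[Theorem 2.1]{SW}. The decay of $e^{-iH_0t}(H_0-\lambda_0-\mu-i0)^{-1}P_c$, which is assumed there, is not needed. We do not derive an analogue of the transient exponential law in \cite[Theorem 2.2]{SW}.

\section{Application: the Schr\"odinger equation}

Let $\cH=L^2(\R^d)$, $d\geq1$, $H_0=-\Delta+V$ and $w=\lan x\ran^{-5}$. We assume:

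\nit{\bf (V)} $V$ and $\beta$ are real, and $|V(x)|+|\beta(x)|\le C\lan x\ran^{-10}$. The function $\beta$ is continuous and not identically zero.

\nit{\bf (Z)} Zero is not an eigenvalue of $H_0$, and (H3) holds.

\medskip
For $d\le3$, condition (Z) holds whenever zero is neither an eigenvalue nor a resonance. One may then take $D(t)=C\lan t\ran^{-3/2}$ for $d=3$ \cite{JK} and $d=1$ \cite{Mu,Sch}, and $D(t)=C(2+t)^{-1}\log^{-2}(2+t)$ for $d=2$ \cite{Mu,EG}.

Under (V) there are no positive eigenvalues. The negative eigenvalues have finite total multiplicity and exponentially decaying eigenfunctions \cite{RS4}. We assume that there is at least one. Then (H1)--(H4) hold, with $b=\lan x\ran^{10}\beta$. Our principal result is that (H5) holds as well.

\begin{theo}\label{th:qp}
Assume (V) and (Z), and let $f$ be a real trigonometric polynomial that is not periodic. Then (H5) holds. Hence the conclusions of Theorem \ref{th:abs} hold for (\ref{eq:model}) for all sufficiently small $\ve>0$.
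\end{theo}

Negative $\ve$ is covered by changing the sign of $\beta$. The eigenvalues may be degenerate, and sums of forcing frequencies may equal differences of eigenvalues or binding energies.

The next result includes periodic forcing and bounds $M$ locally uniformly in the frequencies.

\begin{theo}\label{th:two}
Assume (V) and (Z), and let $P$ have rank one. Let $\mathcal M$ be a compact subset of $\{(\mu_1,\mu_2):0<\mu_1<\mu_2\}$. There is an integer $M_*=M_*(V,\beta,\mathcal M)$ with the following property. Let
\[
f(t)=A_1\cos(\mu_1t+\theta_1)+A_2\cos(\mu_2t+\theta_2),\qquad A_1A_2\ne0,\quad(\mu_1,\mu_2)\in\mathcal M,
\]
and suppose that $\mu_1/\mu_2$ is not a quotient of two positive integers whose sum is at most $2M_*$. Then (H5) holds, and Theorem \ref{th:abs} applies with $M\le M_*$.
\end{theo}

Both theorems are proved in section 7. The proofs give no explicit values for $M$, $M_*$ or $\ve_0$.

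\section{Decomposition and derivation of the cascade}

In this section and the next we estimate the retarded propagator
\[
(\cR h)(t)=-i\int_{-\infty}^twU(t,s)w\,h(s)\,ds .
\]
Let $h\in L^2(\R;\cH)$ have compact support, and put $\phi(t)=i\int_{-\infty}^tU(t,s)wh(s)\,ds$, so that $w\phi=-\cR h$. The function $\phi$ is bounded and vanishes for large negative $t$. Fix $\gamma>0$ and set
\[
\hat\phi(E)=(2\pi)^{-1/2}\int e^{i(E+i\gamma)t}\phi(t)\,dt,\qquad y(E)=w\hat\phi(E).
\]
Define $\hat h$ in the same way. Transforming Duhamel's formula gives
\begin{equation}
\hat\phi(E)=(H_0-E-i\gamma)^{-1}w\,q(E),\qquad q(E)=\hat h(E)-\ve\sum_{\nu\in S}f_\nu\,b\,y(E-\nu).\label{eq:lap}
\end{equation}
We use the finite quantities
\[
Y=\|y\|_{L^2(\R;\cH)},\qquad K=\|\hat h\|_{L^2(\R;\cH)},\qquad J=\gamma^{1/2}\|\hat\phi\|_{L^2(\R;\cH)}.
\]
The first proposition bounds the total flux $J^2$.

\begin{prop}\label{pr:flux} $J^2\le KY$.
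\end{prop}

\begin{proof}
By unitarity, $\frac{d}{dt}\|\phi\|^2=2\Re(\phi,iwh)\le2\|w\phi\|\,\|h\|$. Multiply by $e^{-2\gamma t}$, integrate by parts, and use the Cauchy--Schwarz inequality and Plancherel's theorem.
\end{proof}

Now let $\delta$ be real, $z=\delta+i\gamma$ and $0<\ve\le1$. Define the bound state amplitudes and their rescaled sum by
\[
a_E=P_E\hat\phi(E+\delta),\qquad \psi=\sum_{E\in\Sigma}\ve^{-\ell(E)}a_E .
\]
Then $a_E=0$ for $E\notin\Sigma$, and (\ref{eq:lap}) gives the decomposition
\begin{equation}
y(E+\delta)=wa_E+G_E(z)\,q(E+\delta).\label{eq:decomp}
\end{equation}
Below, $o(1)$ denotes a quantity that tends to zero as $(\ve,z)\to(0,0)$, independently of $h$.

\begin{prop}\label{pr:exp}
There is a finite set $\cF'\subset\cE$ such that, for $E\in\cF$ and small $z$,
\[
\big\|\ve^{-\ell(E)}q(E+\delta)-q_E(\psi)\big\|\le o(1)\|\psi\|+C\ve^{-\ell(E)}r(\delta),
\]
where
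\[
r(\delta)=\sum_{E'\in\cF'}\Big(\|\hat h(E'+\delta)\|+\ve^{M+1}\|y(E'+\delta)\|\Big).
\]
\end{prop}

\begin{proof}
By (\ref{eq:lap}) and (\ref{eq:decomp}),
\[
q(E+\delta)=\hat h(E+\delta)-\ve\sum_{\nu\in S}f_\nu b\,\big[wa_{E-\nu}+G_{E-\nu}(z)\,q(E-\nu+\delta)\big].
\]
Fix an integer $N\ge M$ and iterate this identity $N$ times. Only finitely many energies occur, and the corresponding operators $G_{E'}(z)$ are bounded for small $z$. The terms containing $\hat h$ are $O(r(\delta))$. The terms that still contain $q$ carry the factor $\ve^N$, so by (\ref{eq:lap}) they too are $O(r(\delta))$.

The other terms are indexed by paths $E_0,E_1,\dots,E_n=E$ with $E_0\in\Sigma$, $1\le n\le N$ and $\nu_j=E_j-E_{j-1}\in S$. After multiplication by $\ve^{-\ell(E)}$, such a term is
\[
\ve^{\,n+\ell(E_0)-\ell(E)}\,(-f_{\nu_n}b)\,G_{E_{n-1}}(z)\cdots G_{E_1}(z)\,(-f_{\nu_1}b)\,wP_{E_0}\psi .
\]
The exponent of $\ve$ is nonnegative, and it vanishes exactly when every step is tight. So the paths that are not tight contribute $o(1)\|\psi\|$. In the tight paths we replace each $G_{E_j}(z)$ by $G_{E_j}$, again with error $o(1)\|\psi\|$. A tight path from $\Sigma$ to $E$ has length at most $M$, so all of them occur. By (\ref{eq:cascade}) their sum is $q_E(\psi)$.
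\end{proof}

\section{Estimates for the bound state amplitudes}

\begin{prop}\label{pr:amp}
There is $\eta>0$ such that, for $0<\ve,\gamma\le\eta$ and $\lambda\in\Sigma$,
\[
\|P_\lambda\hat\phi\|_{L^2((\lambda-\eta,\lambda+\eta);\cH)}\le C\ve^{-M}(J+K)+C\ve Y .
\]
\end{prop}

\begin{proof}
For $E\in\cF$ define a seminorm on $\cH$ by
\[
|q|_{E,z}^2=(q,\Im G^c(E+z)q)+\|P_Ewq\|^2 .
\]
It satisfies $|q|_{E,z}\le C\|q\|$. By (\ref{eq:rate}) and the continuity of $G^c$,
\[
\Gamma_E(\psi)^{1/2}\le|q_E(\psi)|_{E,z}+o(1)\|\psi\| .
\]
For $q=q(E+\delta)$, the first equation in (\ref{eq:lap}) gives
\[
(q,\Im G^c(E+z)q)=\gamma\|P_c\hat\phi(E+\delta)\|^2,\qquad P_Ewq=-za_E .
\]
Therefore
\[
\big|\ve^{-\ell(E)}q(E+\delta)\big|_{E,z}\le\ve^{-\ell(E)}\gamma^{1/2}\|\hat\phi(E+\delta)\|+|z|\,\|\psi\| .
\]
Combining these bounds with Proposition \ref{pr:exp} and (\ref{eq:coercive}), we get
\[
\|\psi\|\le o(1)\|\psi\|+C\sum_{E\in\cF}\ve^{-\ell(E)}\Big(\gamma^{1/2}\|\hat\phi(E+\delta)\|+r(\delta)\Big).
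\]
Choose $\eta$ so that the factor $o(1)$ is at most $1/2$ when $\ve,\gamma,|\delta|\le\eta$. Since $\|a_\lambda\|\le\ve^{\ell(\lambda)}\|\psi\|$ and $\ell(E)-\ell(\lambda)\le M$,
\[
\|P_\lambda\hat\phi(\lambda+\delta)\|\le C\ve^{-M}\sum_{E\in\cF}\Big(\gamma^{1/2}\|\hat\phi(E+\delta)\|+r(\delta)\Big).
\]
Now take the $L^2$ norm over $|\delta|\le\eta$.
\end{proof}

\begin{prop}\label{pr:R}
For small $\ve>0$, $\cR$ is bounded on $L^2(\R;\cH)$, with norm at most $\Lambda=C\ve^{-2M}$.
\end{prop}

\begin{proof}
By (\ref{eq:lap}),
\[
y(E)=G^c(E+i\gamma)q(E)+\sum_{\lambda\in\Sigma}wP_\lambda\hat\phi(E),
\]
and $\|P_\lambda\hat\phi(E)\|\le C\eta^{-1}\|q(E)\|$ when $|E-\lambda|\ge\eta$. Also $\|q\|_{L^2}\le K+C\ve Y$. The number $\eta$ is now fixed, so Propositions \ref{pr:amp} and \ref{pr:flux} give
\[
Y\le C\ve^{-M}\big(\sqrt{KY}+K\big)+C\ve Y .
\]
Since $Y$ is finite, $Y\le C\ve^{-2M}K$ for small $\ve$, uniformly in $\gamma\le\eta$. By Plancherel's theorem this says $\|e^{-\gamma t}\cR h\|_{L^2}\le C\ve^{-2M}\|e^{-\gamma t}h\|_{L^2}$. Let $\gamma\downarrow0$ and use Fatou's lemma.
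\end{proof}

\section{Scattering and local decay}

We now prove Theorem \ref{th:abs}. We may assume $\Lambda\ge1$.

\nit\underline{Proof of (a).} For $h$ of compact support,
\[
\Big\|\int U(0,s)wh(s)\,ds\Big\|^2=2\Re\int\big(h(t),i\cR h(t)\big)\,dt\le2\Lambda\|h\|_{L^2}^2 .
\]
Statement (a) is the dual of this inequality.

\nit\underline{Proof of (b).} The same computation, with (H3) and Young's inequality, gives
\[
\Big\|\int e^{iH_0s}P_cwh(s)\,ds\Big\|\le C\|h\|_{L^2}.
\]
By (a), $\ve fbw\phi\in L^2(\R;\cH)$. Duhamel's formula then shows that $e^{iH_0t}P_c\phi(t)$ converges as $t\to\pm\infty$. The function $\|P\phi(t)\|^2=\|w\Pi w\phi(t)\|^2$ is integrable by (a) and has a bounded derivative, so it tends to zero.

\nit\underline{Proof of (c).} We compare $U$ with a damped flow. Put
\[
H_1=H_0-iP,\qquad B(t)=\ve f(t)b+i\Pi,
\]
so that $H_0+\ve W(t)=H_1+wB(t)w$. The doubling condition on $D$ implies $e^{-t}\le CD(t)$, and hence $\|we^{-iH_1t}w\|\le CD(t)$ for $t\ge0$.

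Define $\cR_1$ like $\cR$, with $e^{-iH_1(t-s)}$ in place of $U(t,s)$, and let $\cK=\cR_1B$. Duhamel's formula gives $\cR=\cR_1+\cR B\cR_1$, so $(1+\cR B)(1-\cK)=1$. Thus, for $v\in L^2(\R;\cH)$ vanishing for large negative $t$,
\begin{equation}
\|v\|_{L^2}\le C\Lambda\|(1-\cK)v\|_{L^2}.\label{eq:inv}
\end{equation}

By taking adjoints it suffices to treat $t\ge s$. The bounds used below are invariant under time translation, so we take $s=0$. Let $\|\varphi\|=1$, and put $v(t)=wU(t,0)w\varphi$ for $t\ge0$ and $v(t)=0$ for $t<0$. Then
\begin{equation}
v=v_0+\cK v,\qquad \|v_0(t)\|\le CD(|t|).\label{eq:volt}
\end{equation}
For $L\ge1$ and $a\in\R$ let $\chi_a(t)=e^{-|t-a|/L}$ and $n(a)=\|\chi_av\|_{L^2}$. The function $n$ is bounded, because $v$ is. For $r\geq 0$,
\[
|\chi_{a-r}-\chi_a|\le\min(1,r/L)\,(\chi_{a-r}+\chi_a).
\]
Apply (\ref{eq:inv}) to $\chi_av$, and estimate the commutator of $\chi_a$ and $\cK$ by Minkowski's inequality. This gives
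\begin{equation}
n(a)\le C\Lambda\big(\|\chi_av_0\|_{L^2}+\mathcal Tn(a)\big),\qquad
\mathcal Tn(a)=\int_0^\infty D_L(r)\big(n(a)+n(a-r)\big)\,dr,\label{eq:n}
\end{equation}
where $D_L(r)=\min(1,r/L)D(r)$. Note that $I_L=\int_0^\infty D_L\to0$ as $L\to\infty$.

Let $\Omega(a)=D(L+|a|)$. If $r\le(L+|a|)/2$, then $\Omega(a-r)\le C\Omega(a)$. If $r>(L+|a|)/2$, then $D_L(r)\le C\Omega(a)$. Since $\int_\R\Omega\le2I_L$, we obtain
\[
\mathcal T\Omega\le CI_L\,\Omega,\qquad \mathcal T1=2I_L .
\]
The doubling condition also gives $D(|t|)\le CD(L)^{-1}\Omega(t)$ and $\Omega(t)\le C(1+|t-a|/L)^C\,\Omega(a)$. Hence
\[
\|\chi_av_0\|_{L^2}\le CL^{1/2}D(L)^{-1}\Omega(a).
\]
Choose $L$ so that $\Lambda I_L$ is sufficiently small, and iterate (\ref{eq:n}). The remainder tends to zero because $n$ is bounded. We conclude that
\[
n(a)\le C_\ve D(|a|),\qquad C_\ve=C\Lambda L^{1/2}D(L)^{-1}.
\]
In particular $\int_j^{j+1}\|v\|\,dt\le CC_\ve D(j)$ for integers $j\ge0$. Insert this in (\ref{eq:volt}) and split the integral over $[0,t]$ at $t/2$. The result is $\|v(t)\|\le CC_\ve D(t)$.

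If $D=C\lan t\ran^{-p}$, then $I_L\le CL^{-\min(p-1,1/2)}$. So $L$ and $C_\ve$ can be bounded by powers of $\Lambda$. This completes the proof of Theorem \ref{th:abs}. \qed

\section{Verification of the resonance condition}

We return to the setting of section 3 and assume (V) and (Z). The following proposition says that a nonzero cascade with at least two positive frequencies radiates at arbitrarily high orders.

\begin{prop}\label{pr:rigid}
Let $S_+\subset(0,\infty)$ be a finite set with at least two elements, and let $f_\nu$, $\nu\in S_+$, be nonzero complex numbers. For integers $k\ge0$ let $\cE_k\subset\R$ be finite, and let $u_{k,E}\in L^{2,-5}$, with $u_{k,E}=0$ if $E\notin\cE_k$ or $k<0$. Suppose that for all $k\ge0$ and all $E$
\begin{equation}
(-\Delta+V-E)u_{k,E}=g_{k,E},\qquad g_{k,E}=-\beta\sum_{\nu\in S_+}f_\nu u_{k-1,E-\nu}.\label{eq:chain}
\end{equation}
Suppose also that, for some $k_0\geq1$ and all $k\ge k_0$, we have $\cE_k=\cE_{k-1}+S_+\subset(0,\infty)$ and
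\begin{equation}
u_{k,E}=(H_0-E-i0)^{-1}g_{k,E},\qquad \Im(g_{k,E},u_{k,E})=0\qquad(E\in\cE_k).\label{eq:dark}
\end{equation}
Then $u_{0,E}=0$ for every $E$.
\end{prop}

We prove this through three lemmas. The hypotheses imply that $\#\cE_k\le C^{k}$ and $\cE_k\subset[ck,Ck]$ for large $k$.

We need three facts from \cite{Ag} (Theorems 3.2 and 4.1 and Appendix A). Let $E>0$, $s>1/2$ and $R_0=(-\Delta-E-i0)^{-1}$.
\begin{itemize}
\item[(i)] $R_0$ exists as a norm limit of operators $L^{2,s}\to L^{2,-s}$, and its norm is $O(E^{-1/2})$ as $E\to\infty$.
\item[(ii)] For $h\in L^{2,s}$, $\Im(h,R_0h)=0$ if and only if the Fourier transform of $h$ has zero trace on the sphere of radius $\sqrt E$.
\item[(iii)] In that case $R_0h\in L^{2,s-1}$.
\end{itemize}

\begin{lem}\label{le:coef}
Let $a_k=9(k-k_0)+4$. For all large $k$ and all $E\in\cE_k$,
\[
\|wu_{k,E}\|\le\frac{C^k}{\sqrt{k!}},\qquad \big\||x|^{a_k}u_{k,E}\big\|\le\frac{C^k}{k!}.
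\]
\end{lem}

\begin{proof}
Let $k\ge k_0$, $u=u_{k,E}$ and $h=g_{k,E}-Vu\in L^{2,5}$. By (\ref{eq:dark}) and the resolvent identity, $u=R_0h$. Since $V$ is real, $\Im(h,u)=0$. For large $k$, (i) gives
\[
\|wu\|\le Ck^{-1/2}\Big(\|wu\|+\max_{E'}\|wu_{k-1,E'}\|\Big),
\]
and the first bound follows.

Next we show by induction that $u_{k,E}\in L^{2,a_k}$ for $k\geq k_0$. We have $g_{k,E}\in L^{2,a_k+1}$. This is clear for $k=k_0$, and for larger $k$ it follows from the induction hypothesis and (V). If $u\in L^{2,a}$ with $a\ge-5$, then $h\in L^{2,\min(a+10,\,a_k+1)}$. By (ii) and (iii), $u\in L^{2,\min(a+9,\,a_k)}$. Finitely many repetitions give $u\in L^{2,a_k}$ and $h\in L^{2,a_k+1}$.

Lemma \ref{le:A1} of the appendix now applies. Since $|x||V|$ and $|x|^{10}|\beta|$ are bounded, for $k>k_0$
\[
2\sqrt{Ea_k}\,\big\||x|^{a_k}u\big\|\le C\big\||x|^{a_k}u\big\|+C\max_{E'}\big\||x|^{a_{k-1}}u_{k-1,E'}\big\| .
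\]
For large $k$ we have $\sqrt{Ea_k}\ge ck$, and the second bound follows.
\end{proof}

Define
\[
u(\kappa,\tau)=\sum_{k\ge0}\sum_{E\in\cE_k}\kappa^ke^{-E\tau}u_{k,E},\qquad \zeta(\tau)=\sum_{\nu\in S_+}f_\nu e^{-\nu\tau}.
\]
By Lemma \ref{le:coef}, equation (\ref{eq:chain}) and elliptic regularity, $wu$ is an entire function of $(\kappa,\tau)\in\C^2$ with values in $H^2(\R^d)$. By (\ref{eq:chain}),
\begin{equation}
\partial_\tau u=\Delta u-\big(V+\kappa\zeta(\tau)\beta\big)u .\label{eq:heat}
\end{equation}

The function $\zeta$ has a zero $\tau_0\in\C$. Otherwise Hadamard's factorization theorem would make it a single exponential, contradicting the linear independence of exponentials. This is the only place where we need two frequencies.

\begin{lem}\label{le:growth}
Let $\sigma=101/204$, so that $\sigma<1/2$. For $|\kappa|\ge1$ and $|\tau-\tau_0|\le1$,
\[
\|wu(\kappa,\tau)\|\le e^{C|\kappa|^{3/4}},\qquad \|wu(\kappa,\tau_0)\|\le e^{C|\kappa|^{\sigma}} .
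\]
\end{lem}

\begin{proof}
Put $\rho=|\kappa|^{1/17}$. For $\tau$ in a fixed compact set, the second bound of Lemma \ref{le:coef} gives
\begin{equation}
\|wu(\kappa,\tau)\|_{L^2(|x|\ge\rho)}\le C|\kappa|^C+\rho^{C}\sum_k\frac{(C|\kappa|\rho^{-9})^k}{k!}\le e^{C|\kappa|^{8/17}}.\label{eq:ext}
\end{equation}
The polynomial term accounts for the finitely many small $k$. By Cauchy's estimate in $\tau$ and (\ref{eq:heat}), $\Delta u$ obeys a bound of the same form. Interior elliptic estimates then bound the $H^1$ norm of $u$ on $2\rho\le|x|\le3\rho$ by $\exp(C|\kappa|^{8/17})$.

Let $\chi\in C_0^\infty(|x|<3)$ equal $1$ on $|x|\le2$. For $0<T\le1$ put
\[
y(s,x)=\chi(x/\rho)\,u(\kappa,\tau-T+s)(x),\qquad 0\le s\le T.
\]
Then $|(\partial_s-\Delta)y|\le Q|y|+|F|$. Here $Q\geq1$ is any bound for $|V+\kappa\zeta\beta|$ on this time interval. The term $F$ comes from the cutoff and satisfies $\|F(s)\|\le\exp(C|\kappa|^{8/17})$. By Lemma \ref{le:A2} and (\ref{eq:ext}),
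\[
\log\|wu(\kappa,\tau)\|\le C\big(|\kappa|^{8/17}+\rho^2/T+\rho^{4/3}Q^{2/3}+TQ\big).
\]

For general $\tau$ take $T=|\kappa|^{-1/3}$ and $Q=C|\kappa|$. The four exponents of $|\kappa|$ are $\frac8{17},\frac{23}{51},\frac{38}{51},\frac23$, all less than $\frac34$.

For $\tau=\tau_0$ we have $|\zeta|\le CT$ on the interval. Take $T=|\kappa|^{-3/8}$ and $Q=C|\kappa|^{5/8}$. The exponents are $\frac8{17},\frac{67}{136},\frac{101}{204},\frac14$, all at most $\sigma$.
\end{proof}

We next follow a curve from $\tau_0$ along which $\zeta\,d\tau$ has constant phase. Write
\[
Z(\tau)=\int_{\tau_0}^\tau\zeta=c_0(\tau-\tau_0)^m\big(1+O(\tau-\tau_0)\big),\qquad c_0\in\C\setminus\{0\}.
\]
Taking an $m$-th root and inverting gives an analytic curve $\tau(\xi)$, $0\le\xi\le\xi_0$, with
\[
\tau(0)=\tau_0,\qquad\tau'(0)=1,\qquad Z(\tau(\xi))=c_0\xi^m.
\]
We take $\xi_0\le1/2$ so small that $|\tau'-1|\le1/2$. The function $v(\kappa,\xi)=u(\kappa/c_0,\tau(\xi))$ solves
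\[
\partial_\xi v=\tau'(\xi)(\Delta-V)v-m\kappa\xi^{m-1}\beta v .
\]
Let $\chi$ be either $w$ or a real Lipschitz function of compact support. Take the inner product with $\chi^2v$ and integrate by parts. Since $\Re\tau'\ge1/2$ and $|\tau'|\le3/2$, we get
\begin{equation}
\partial_\xi\|\chi v\|^2\le9\|v\nabla\chi\|^2+3\|V\|_\infty\|\chi v\|^2-2m\xi^{m-1}(\Re\kappa)\int\beta|\chi v|^2dx.\label{eq:energy}
\end{equation}

\begin{lem}\label{le:order}
$\|wv(\kappa,\xi)\|\le Ce^{C|\kappa|^\sigma}$ for all $\kappa\in\C$ and $0\le\xi\le\xi_0$.
\end{lem}

\begin{proof}
Take $\chi=w$ and $\kappa$ imaginary in (\ref{eq:energy}). Since $|\nabla w|\le5w$, Gronwall's inequality and the second bound of Lemma \ref{le:growth} prove the claim on the imaginary axis.

Now let $\|\varphi\|=1$, and in the half-plane $\pm\Re\kappa\geq0$ consider
\[
e^{-C'(\pm\kappa)^\sigma}\big(\varphi,wv(\kappa,\xi)\big).
\]
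For large $C'$ this function is bounded on the imaginary axis, uniformly in $\varphi$ and $\xi$. By the first bound of Lemma \ref{le:growth}, its order of growth is at most $3/4<1$. The Phragm\'en--Lindel\"of theorem \cite[\S5.6]{Ti} extends the bound on the axis to the half-plane.
\end{proof}

\nit\underline{Proof of Proposition \ref{pr:rigid}.} After changing the signs of $\beta$ and of all the $f_\nu$ if necessary, $\beta$ has a positive lower bound on a ball $\mathcal B=\{|x-x_1|<2r\}$. Let $\mathcal B'=\{|x-x_1|<r\}$. Fix $\xi_1\in(0,\xi_0]$, and choose $c_1>0$ such that $2m\xi^{m-1}\beta\ge c_1$ on $\mathcal B$ for $\xi_1/2\le\xi\le\xi_1$.

For $\kappa>0$ use (\ref{eq:energy}) with
\[
\chi(x)=\exp\big(a\sqrt\kappa\,(2r-|x-x_1|)_+\big)-1,\qquad a=\sqrt{c_1/72}.
\]
This weight vanishes outside $\mathcal B$, and $|\nabla\chi|^2\le2a^2\kappa(\chi^2+1_{\mathcal B})$. For large $\kappa$ and $\xi_1/2\le\xi\le\xi_1$ we obtain
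\[
\partial_\xi\|\chi v\|^2\le-\tfrac12c_1\kappa\|\chi v\|^2+\tfrac14c_1\kappa\|v\|_{L^2(\mathcal B)}^2 .
\]
Integration gives
\[
\|\chi v(\kappa,\xi_1)\|^2\le\Big(e^{4ar\sqrt\kappa-c_1\kappa\xi_1/4}+\tfrac12\Big)\sup_\xi\|v(\kappa,\xi)\|^2_{L^2(\mathcal B)} .
\]
On $\mathcal B'$ we have $\chi\ge e^{ar\sqrt\kappa}-1$. By Lemma \ref{le:order}, and since $\sigma<1/2$,
\[
\|v(\kappa,\xi_1)\|_{L^2(\mathcal B')}\le Ce^{C\kappa^\sigma-ar\sqrt\kappa}\to0\qquad(\kappa\to+\infty).
\]

For $\varphi\in L^2(\mathcal B')$, the entire function $(\varphi,v(\kappa,\xi_1))$ therefore has order less than $1/2$ and tends to zero along the positive axis. By the Phragm\'en--Lindel\"of theorem in the slit plane it is bounded. By Liouville's theorem it is zero. Setting $\kappa=0$ gives
\[
\sum_{E\in\cE_0}e^{-E\tau(\xi_1)}u_{0,E}=0\quad\text{on }\mathcal B',\qquad 0<\xi_1\le\xi_0 .
\]
Distinct exponentials are linearly independent on any arc, so each $u_{0,E}$ vanishes on $\mathcal B'$. It solves $(-\Delta+V-E)u_{0,E}=0$ with $V$ bounded, so it vanishes everywhere by unique continuation \cite{RS4}. \qed

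\nit\underline{Proof of Theorem \ref{th:qp}.} We first construct the grading. Let $\nu_*=\max S$. Since $f$ is not periodic, some element of $S$ is not a rational multiple of $\nu_*$. So there is a real-valued $\mathbb Q$-linear function $\ell_1$ on the $\mathbb Q$-span of $\Sigma\cup S$ that vanishes at $\nu_*$ but not on all of $S$.

If $\nu\in S$ and $\ell_1(\nu)\ne0$, then $0<|\nu|<\nu_*$. Recall also that $S=-S$. After multiplying $\ell_1$ by a suitable nonzero real number we therefore have
\begin{equation}
|\nu|/\nu_*+|\ell_1(\nu)|\le1\qquad(\nu\in S),\label{eq:face}
\end{equation}
with equality at some $\nu'>0$ for which $\ell_1(\nu')>0$. Put $\ell(E)=E/\nu_*+\ell_1(E)$. This function is additive, and by (\ref{eq:face}) it is a grading. For every $E$,
\[
S(E)=S_+:=\{\nu\in S:\ell(\nu)=1\}.
\]
The set $S_+$ contains the distinct elements $\nu_*$ and $\nu'$. If $\ell(\nu)=1$, then $\nu\ne0$, and (\ref{eq:face}) forces $\nu=|\nu|$. Thus $S_+\subset(0,\infty)$.

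Suppose that $\psi\ne0$ and $\Gamma_E(\psi)=0$ for all $E$. Let $\ell_*$ be the least value of $\ell(E)$ with $P_E\psi\ne0$. Then $y_E=0$ for $\ell(E)<\ell_*$. Set $\cE_{-1}=\emptyset$ and
\[
\cE_k=(\cE_{k-1}+S_+)\cup\{E\in\Sigma:\ell(E)=\ell_*+k\},\qquad u_{k,E}=w^{-1}y_E\quad(E\in\cE_k).
\]
By induction, $y_E=0$ at all other energies with $\ell(E)=\ell_*+k$. Hence $g_{k,E}=wq_E$ for $E\in\cE_k$.

From the definition of $G_E$, we have $(-\Delta+V-E)u_{k,E}=(1-P_E)wq_E$ in the sense of distributions. Since $\Gamma_E(\psi)=0$ implies $P_Ewq_E=0$, equation (\ref{eq:chain}) holds. For large $k$ no new eigenvalues enter $\cE_k$ and all its elements are positive. Then $P_E=0$ and
\[
\Im(g_{k,E},u_{k,E})=(q_E,\Im G^c(E)q_E)=0,
\]
so (\ref{eq:dark}) holds. Proposition \ref{pr:rigid} gives $u_{0,E}=0$ for all $E$. But $u_{0,E}=P_E\psi$ for $E\in\cE_0$, which contradicts the choice of $\ell_*$. \qed

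\nit\underline{Proof of Theorem \ref{th:two}.} Write $\mu=(\mu_1,\mu_2)$. For a pair $n=(n_1,n_2)$ of integers put $|n|=|n_1|+|n_2|$ and $E_n=\lambda_0+n\cdot\mu$. Let $u_{(0,0)}=\psi_0$, and let $u_n=0$ if $n$ has a negative entry. For all other $n$ define
\[
g_n=-\beta\big(u_{n-(1,0)}+u_{n-(0,1)}\big),\qquad u_n=(H_0-E_n-i0)^{-1}g_n,\qquad \gamma_n(\mu)=\Im(g_n,u_n).
\]
For these $n$ we have $E_n>\lambda_0$, so $\gamma_n$ is nonnegative and continuous in $\mu$.

Because $\mu_1\ne\mu_2$, the energies $E_n$ with $n_1,n_2\geq0$ and $|n|=k$ are distinct. Apply Proposition \ref{pr:rigid} with $S_+=\{\mu_1,\mu_2\}$, $f_\nu=1$ and $u_{|n|,E_n}=u_n$. Since $\psi_0\ne0$, for each $\mu\in\mathcal M$ some $\gamma_n(\mu)$ is positive. By compactness, $n$ can always be chosen with $|n|\le M_*$, for an integer $M_*$ independent of $\mu$.

Now let $f$ be as in the theorem and fix such an $n$. Let $\ell(E)$ be the least number of steps from $\lambda_0$ to $E$. Consider a path from $\lambda_0$ to $E_n$ with at most $|n|$ steps, and let $n'_j$ be its number of steps $+\mu_j$ minus its number of steps $-\mu_j$. Then $(n-n')\cdot\mu=0$ and $|n-n'|\le2M_*$. The assumption on $\mu_1/\mu_2$ forces $n'=n$.

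So $\ell(E_n)=|n|$, and the tight paths from $\lambda_0$ to $E_n$ are exactly those with $n_1$ steps $+\mu_1$ and $n_2$ steps $+\mu_2$. It follows that
\[
\Gamma_{E_n}(\psi_0)=|A_1/2|^{2n_1}|A_2/2|^{2n_2}\gamma_n(\mu)>0 .
\]
Thus (H5) holds with $\cF=\{E_n\}$ and $M=|n|$. \qed

\section{Appendix A: Two Carleman estimates}

Both estimates are of known type. We include proofs because the dependence on the parameters matters. The first is \cite[Proposition 14.7.1]{Ho}.

\begin{lem}\label{le:A1}
Let $E>0$, $a\ge2$, $u\in L^{2,a}$ and $(\Delta+E)u\in L^{2,a+1}$. Then
\[
2\sqrt{Ea}\,\big\||x|^au\big\|\le\big\||x|^{a+1}(\Delta+E)u\big\| .
\]
\end{lem}

\begin{proof}
First let $u\in C_0^\infty(\R^d\setminus\{0\})$. Put $|x|=e^t$ and $v=|x|^{a-1+d/2}u$. The right side is the norm of $Lv-2a\partial_tv$ in $L^2(\R\times S^{d-1})$, where
\[
L=\partial_t^2+\Delta_{S^{d-1}}+c_{a,d}+Ee^{2t}
\]
and $c_{a,d}$ is a real constant. Its square is at least
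\[
-4a\Re(Lv,\partial_tv)=4aE\|e^tv\|^2=4aE\big\||x|^au\big\|^2.
\]
In general $u\in H^2_{\rm loc}$ and $\nabla u\in L^{2,a}$ by elliptic regularity. Cutting off at $|x|\sim R$ and at $|x|\sim1/R$ therefore produces errors that vanish as $R\to\infty$. Mollification completes the proof.
\end{proof}

The second is a version of the observability estimate of \cite{FI,FZ}.

\begin{lem}\label{le:A2}
Let $0<T\le1$ and $\rho,Q\ge1$. Let $y\in C^1([0,T];H^2(\R^d))$ be supported in a fixed compact subset of $\{|x|<3\rho\}$, and suppose that $|(\partial_s-\Delta)y|\le Q|y|+|F|$. Then, with an absolute constant $C$,
\[
\|y(T)\|\le\exp\Big(C\big(\rho^2/T+\rho^{4/3}Q^{2/3}+TQ\big)\Big)\sup_s\|F(s)\| .
\]
\end{lem}

\begin{proof}
Fix $x_0$ with $|x_0|=4\rho$, so that $\rho\le|x-x_0|\le7\rho$ on the support of $y$. Put
\[
\alpha=\frac4T+\Big(\frac Q\rho\Big)^{2/3},\qquad\theta(s)=\frac{\alpha T^2}{s(T-s)},\qquad p(x)=|x-x_0|^2-50\rho^2,\qquad\Phi=\theta p .
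\]
Then $-49\rho^2\le p\le-\rho^2$ on the support, and $\theta\ge4\alpha$. Since $\alpha T\ge4$, we have $|\theta'|\le\theta^2/4$ and $|\theta''|\le\theta^3/6$.

On $L^2((0,T)\times\R^d)$ write $e^\Phi(\partial_s-\Delta)e^{-\Phi}=\mathcal S+\mathcal A$, with symmetric and antisymmetric parts
\[
\mathcal S=-\Delta-|\nabla\Phi|^2-\partial_s\Phi,\qquad\mathcal A=\partial_s+2\nabla\Phi\cdot\nabla+\Delta\Phi .
\]
Their commutator is
\[
[\mathcal S,\mathcal A]=-8\theta\Delta+(32\theta^3+16\theta\theta')|x-x_0|^2+\theta''p .
\]
The first term is nonnegative. On the support of $y$ the remaining terms sum to at least $16\theta^3\rho^2\ge(32Q)^2$.

The function $e^\Phi y$ vanishes rapidly at $s=0$ and $s=T$, so there are no boundary terms. We obtain, first for smooth $y$ and then by approximation,
\[
32Q\|e^\Phi y\|_{L^2_{s,x}}\le\|e^\Phi(\partial_s-\Delta)y\|_{L^2_{s,x}}\le Q\|e^\Phi y\|_{L^2_{s,x}}+\sqrt T\sup_s\|F(s)\| .
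\]
For $T/4\le s\le3T/4$ we have $\Phi\ge-300\alpha\rho^2$. Hence at some $s_0$ in this interval
\[
\|y(s_0)\|\le e^{300\alpha\rho^2}\sup_s\|F(s)\|.
\]
The usual energy inequality gives $\|y(T)\|\le e^{QT}\big(\|y(s_0)\|+\sup_s\|F(s)\|\big)$. Since $\alpha\rho^2=4\rho^2/T+\rho^{4/3}Q^{2/3}$, the lemma follows.
\end{proof}

\end{document}
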